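\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\def\ce{{\mathcal E}}
\def\ck{{\mathcal K}}
\def\cl{{\mathcal L}}
\def\cam{{\mathcal M}}
\def\bc{{\mathbb C}}
\def\eps{\varepsilon}
\def\id{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Quantum logarithmic Sobolev inequalities]{Quantum logarithmic Sobolev inequalities do not tensorize}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An ergodic, trace-symmetric quantum Markov semigroup on a full matrix algebra is constructed, whose logarithmic Sobolev constant is strictly larger than that of its tensor square. A second semigroup has the same property for the modified logarithmic Sobolev constant. The tensorization problem thus has a negative answer for both inequalities. The examples come from energy forms on small graphs whose vertices carry matrix algebras of different sizes. We deduce that hypercontractive estimates and rates of entropy decay need not pass to tensor products.
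\end{abstract}
\maketitle

\section{Introduction}

This note contains two examples of quantum Markov semigroups whose logarithmic Sobolev constants drop when the semigroup is tensored with itself.

Let $e^{-t\cl}$ be a semigroup of unital completely positive maps on $M_d(\bc)$, symmetric with respect to the normalized trace $\tau$. Its energy form is $\ce(x,y)=\tau(x^*\cl y)$, and the entropy of $f\geq0$ is $\Ent(f)=\tau(f\log f)-\tau(f)\log\tau(f)$. The logarithmic Sobolev constant $\alpha_2(\cl)$ and the modified logarithmic Sobolev constant $\alpha_1(\cl)$ are the largest numbers for which
\begin{equation}\label{constants}
\alpha_2\Ent(x^2)\leq\ce(x,x),\qquad \alpha_1\Ent(f)\leq\ce(f,\log f)
\end{equation}
hold for all positive $x$ and all positive invertible $f$. Two independent copies of the system are governed by $\cl^{(2)}=\cl\otimes\id+\id\otimes\cl$. The tensorization problem asks whether $\alpha_i(\cl^{(2)})=\alpha_i(\cl)$.

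Our first example satisfies $\alpha_2(\cl^{(2)})<\alpha_2(\cl)$ (Theorem \ref{LSI}). It is a perturbation of the depolarizing semigroup by an average of orthogonal conjugations. It also provides quantum channels which are contractions from $L^2$ to $L^q$, for some $q>2$, while their tensor squares are not.

Our second example satisfies $\alpha_1(\cl^{(2)})<\alpha_1(\cl)$ (Theorem \ref{MLSI}). Hence two non-interacting copies of a system, started in a suitable joint state, can lose relative entropy at a lower rate than any state of a single copy.

Tensorization has been a basic feature of logarithmic Sobolev inequalities since Gross \cite{Gr1} used it to pass from the two-point space to the Gaussian measure. For finite Markov chains it holds for both constants \cite{DS,BT}. The noncommutative theory began in \cite{Gr2} and was developed in \cite{OZ,KT}. There the classical proof, which freezes one of the two variables, is not available, and the question of whether tensorization survives has come up repeatedly (see \cite{TPK,BK,BDR,GR}).

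\noindent The positive results are of three kinds. The constant $\alpha_2$ tensorizes for special families, such as unital qubit semigroups \cite{Ki} and generalized depolarizing semigroups on a qubit \cite{BDR}. There are lower bounds which are uniform in the number of factors, of the order of the spectral gap divided by $\log d$ \cite{TPK,MSW}. Finally, there are complete versions of the inequalities, designed to tensorize \cite{BK,GJL}, and the complete modified constant of a symmetric semigroup is positive in finite dimension \cite{GR}.

\noindent The closest negative results concern a second factor which does not evolve. Adding such a factor can lower the modified constant \cite{BGJ}, and it destroys the logarithmic Sobolev inequality \cite{BR}. In both statements the product semigroup is not ergodic, and entropy is measured relative to its fixed point algebra, so they leave the problem for \eqref{constants} open. We know of no earlier counterexample with ergodic factors.

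\smallskip
\noindent Let us explain how the examples are built.
\smallskip

\noindent The scheme resembles that of the noncommutative Sierpinski gasket of Cipriani, Guido, Isola and Sauvageot \cite{CGIS}. They quantize a graph by placing matrix algebras of different sizes at its vertices, and they give an edge the energy $\tr|x(e^+)-x(e^-)|^2$. They then prove a Sobolev inequality by combining a classical inequality with the domination of the operator norm by the Hilbert--Schmidt norm \cite[Section 4]{CGIS}. A domination of this kind does not extend to matrix coefficients, so an inequality proved with it carries no guarantee for two copies. This suggests using a similar domination to produce inequalities which are sharp enough to fail for two copies.

\noindent We start from a single vertex carrying $M_n(\bc)$, with $k$ loops, each glued by an orthogonal matrix $U_g$. The matrices are chosen so that the operator norm of a combination of short words is dominated by the $\ell^2$ norm of its coefficients, as in Haagerup's inequality \cite{Ha}. Then every pure state has $k$ almost orthogonal neighbours, and it can lower its energy only by spreading over them, at a known price in entropy. For the maximally entangled state of two copies, the neighbours reached from the first copy coincide with those reached from the second. Both energies are lowered, and the price is paid once.

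\noindent This shows that the additive defect in the two inequalities can more than double. To turn this into a statement on $\alpha_2$ and $\alpha_1$ we glue further vertices, whose role is to remove the defect with almost no waste. One scalar vertex is enough for $\alpha_2$. For $\alpha_1$ we need a path of length two.

\noindent Testing a product of channels on the maximally entangled state is the device of Hayden and Winter \cite{HW} and of Hastings \cite{Has} for the minimum output entropy. The use of Haagerup's inequality and strong convergence for the one-copy estimate in that problem is due to Collins \cite{Co}. Lemma \ref{tight} below is a sharpening, for large defects, of a lemma of Rothaus \cite{Ro}.

\noindent In our examples the dimension is large and not explicit, and the relative loss is small. We do not decide whether the ratio $\alpha_i(\cl^{(2)})/\alpha_i(\cl)$ is bounded below by a universal constant.

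\section{Energy forms with matrix-valued vertices}

\subsection{Generators and their restriction to abelian subalgebras}

Let $\cam$ be a finite-dimensional $C^*$-algebra with a faithful tracial state $\tau$.

\begin{dfn}
A \emph{generator} on $(\cam,\tau)$ is a map $\cl=\kappa(\id-\Theta)$, where $\kappa>0$ and $\Theta$ is unital, completely positive and self-adjoint on $L^2(\cam,\tau)$. We set $\ce(x,y)=\tau(x^*\cl y)$ and $\ce[x]=\ce(x,x)$, and we define $\alpha_2(\cl)$, $\alpha_1(\cl)$ by \eqref{constants}.
\end{dfn}

Sums of generators are generators. So is $\cl^{(2)}$, whose form we denote by $\ce^{(2)}$. If one of the two constants is positive, the kernel of $\cl$ consists of the scalars, that is, the semigroup is ergodic.

On the functions of one self-adjoint element $x=\sum_i\lambda_ip_i$ the form is that of a classical weighted graph: for real functions $g,h$,
\begin{equation}\label{graph}
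\ce(g(x),h(x))=\frac\kappa2\sum_{i,j}\tau(p_i\Theta(p_j))\,
\big(g(\lambda_i)-g(\lambda_j)\big)\big(h(\lambda_i)-h(\lambda_j)\big),
\end{equation}
and the weights $\tau(p_i\Theta(p_j))$ are nonnegative. In particular $\ce(f,\log f)\geq0$, and $\ce[g(x)]\leq\ce[x]$ when $g$ is $1$-Lipschitz.

We write $M_n$ for $M_n(\bc)$, $\tr$ for the non-normalized trace, and $S(\rho)=-\tr\rho\log\rho$ for the entropy of a density matrix. Recall that $S(\rho)\leq-\sum_i p_i\log p_i$ whenever $\rho$ is a convex combination, with weights $p_i$, of rank-one projections.

\subsection{A vertex with free loops}

Let $k\geq4$ be even, let $\Gamma$ be the free group on $k/2$ generators, and let $\Sigma$ be the set of the generators and their inverses, so that $|\Sigma|=k$. Denote by $\lambda$ the regular representation. We use two known theorems.
\begin{itemize}
\item (Haagerup \cite{Ha}) If $a\in\bc\Gamma$ is supported on the reduced words of length $j$, then $\|\lambda(a)\|\leq(j+1)\|a\|_2$.
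\item (Haagerup and Thorbj{\o}rnsen \cite{HT}) There are finite-dimensional unitary representations $\pi_i$ of $\Gamma$ such that $\|\pi_i(a)\|\to\|\lambda(a)\|$ for all $a\in\bc\Gamma$.
\end{itemize}

Given a representation $U$ of $\Gamma$ by real orthogonal $n\times n$ matrices, we set
$$
\Psi(x)=\frac1k\sum_{g\in\Sigma}U_gxU_g^*,\qquad \Psi_1=\Psi\otimes\id,\qquad\Psi_2=\id\otimes\Psi .
$$
Then $\id-\Psi$ is a generator on $M_n$. Its form is $\frac1{2k}\sum_g\tau(|x-U_gxU_g^*|^2)$, the energy of $k$ twisted loops. Let $Q\in M_n\otimes M_n$ be the projection onto $\Omega=n^{-1/2}\sum_ie_i\otimes e_i$.

\begin{prop}\label{loops}
For each $k$ there are such representations, with $n$ arbitrarily large, having the following properties.
\begin{enumerate}
\item For every rank-one projection $P\in M_n$,
$$\|\Psi(P)\|\leq\frac9k,\qquad\tr\big(\Psi(P)^2\big)\leq\frac1k+\frac{16}{k^2}.$$
\item If $y\geq0$ has rank at most $3^k$, then $\tr(y\Psi(y))\leq3k^{-1/2}\tr(y^2)$.
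\item $\Psi_1(Q)=\Psi_2(Q)$, and this matrix has norm at most $9/k$.
\end{enumerate}
\end{prop}
\begin{proof}
Fix an even $m$ with $3^k(m+2)^3\leq(3/2)^m$. On the finite-dimensional space spanned by the words of length at most $m$, the seminorms $\|\pi_i(\cdot)\|$ converge uniformly on bounded sets. So some $\pi=\pi_i$ satisfies $\|\pi(a)\|\leq(j+2)\|a\|_2$ for all $j\leq m$ and all $a$ supported on the words of length $j$. The same bound holds for $\pi\oplus\bar\pi$, which is equivalent to a real orthogonal representation, and for its multiples. Let $U$ be any of these multiples. By duality, for unit vectors $\xi,\zeta$,
\begin{equation}\label{dual}
\sum_{|g|=j}|\langle\zeta,U_g\xi\rangle|^2\leq(j+2)^2,\qquad 0\leq j\leq m,
\end{equation}
and the same is true for $U\otimes1$.

$(1)$ Let $P$ project onto $\xi$. The first bound is \eqref{dual} with $j=1$. Next, $\tr(\Psi(P)^2)=k^{-2}\sum_{g,h\in\Sigma}|\langle\xi,U_{g^{-1}h}\xi\rangle|^2$. The pairs $g=h$ contribute $1/k$, and the other pairs give each word of length $2$ exactly once.

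$(2)$ Let $p$ be the uniform probability on $\Sigma$. Then $\Psi^m(x)=\sum_gp^{*m}(g)U_gxU_g^*$, and $p^{*m}(g)\leq\|\lambda(p)\|^m\leq(2/\sqrt k)^m$ by Haagerup's inequality. Hence \eqref{dual} gives $\tr(P'\Psi^m(P))\leq(2/\sqrt k)^m(m+2)^3$ for rank-one projections $P,P'$. Assume $\tr(y^2)=1$, so that $(\tr y)^2\leq3^k$. Jensen's inequality for the spectral measure of $\Psi$ at $y$ yields
$$
\big(\tr(y\Psi(y))\big)^m\leq\tr(y\Psi^m(y))\leq3^k(m+2)^3(2/\sqrt k)^m\leq(3/\sqrt k)^m .
$$

$(3)$ We have $(1\otimes U_g)\Omega=(U_g^T\otimes1)\Omega=(U_{g^{-1}}\otimes1)\Omega$, and $\Sigma=\Sigma^{-1}$. The norm bound is \eqref{dual} for $U\otimes 1$.
\end{proof}

From now on $\Psi$ is as in Proposition \ref{loops}, and $\ell=\log k$. All estimates for $k\to\infty$ are uniform in $n$ and in the matrices involved.

\section{The logarithmic Sobolev inequality}

In this section
$$
T=\ell^2,\qquad\delta=\ell^3/k,\qquad\ck=T(\id-\Psi).
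$$

\subsection{One copy and two copies of the vertex}

\begin{prop}\label{gain2}
For $k$ large the following statements hold.
\begin{enumerate}
\item For every $x\geq0$ in $M_n$ with $\tr(x^2)=1$,
$$T\tr(x\Psi(x))-S(x^2)\leq\tfrac34\,\delta .$$
\item There is $x\geq0$ in $M_n\otimes M_n$ with $\tr(x^2)=1$ and
$$T\tr\big(x(\Psi_1+\Psi_2)(x)\big)-S(x^2)\geq\tfrac74\,\delta .$$
\end{enumerate}
\end{prop}
\begin{proof}
$(1)$ Write $x=\sum_jx_jP_j$, with orthogonal rank-one projections $P_j$ and $x_1\geq x_2\geq\dots$, so that $x_j^2\leq1/j$. Set
$$
y=\sum_{j\geq2}x_jP_j,\qquad\nu_j=\tr(P_j\Psi(P_1)),\qquad S'=\sum_{j\geq2}x_j^2\log x_j^{-2}\leq S(x^2).
$$
By Proposition \ref{loops} (1) we have $\nu_j\leq9/k$ and $\sum_j\nu_j^2\leq1/k+16/k^2$, and
\begin{equation}\label{split}
\tr(x\Psi(x))\leq\frac9k+2\sum_{j\geq2}\nu_jx_j+\tr(y\Psi(y)).
\end{equation}

Split $y=y'+y''$, where $y'$ collects the indices $j\leq3^k$. Then $\tr(y'^2)\leq S'/\log2$ and $\tr(y''^2)\leq S'/k$. We apply Proposition \ref{loops} (2) to $y'$, and use that $\Psi$ contracts the Hilbert--Schmidt norm for the other terms. For $k$ large this gives
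\begin{equation}\label{tail}
T\tr(y\Psi(y))\leq T\Big(\frac3{\sqrt k\log2}+\frac2{\sqrt{k\log2}}+\frac1k\Big)S'\leq\frac16S'.
\end{equation}

We claim that, for $k$ large and $j\geq2$,
\begin{equation}\label{cross}
2T\nu_jx_j\leq\frac56\,x_j^2\log x_j^{-2}+\frac{2T^2\nu_j^2}{3\ell}.
\end{equation}
If $0<x_j\leq k^{-9/10}$, then $\frac56\log x_j^{-2}\geq\frac32\ell$, and \eqref{cross} follows from the inequality between arithmetic and geometric means. If $x_j>k^{-9/10}$, then $2T\nu_j\leq18\ell^2/k\leq\frac56x_j\log2$, and the first term on the right is enough.

Combining \eqref{split}, \eqref{tail} and \eqref{cross},
$$
T\tr(x\Psi(x))-S'\leq\frac{9\ell^2}k+\frac{2\ell^3}3\Big(\frac1k+\frac{16}{k^2}\Big)=\Big(\frac23+o(1)\Big)\delta .
$$

$(2)$ Let $\Xi=\Psi_1(Q)=\Psi_2(Q)$, which is an average of $k$ rank-one projections. Put $q=\ell^2/k$ and $x=((1-q)Q+q\Xi)^{1/2}$. Then
$$
S(x^2)\leq(1-q)\log\frac1{1-q}+q\log\frac kq\leq q(1+2\ell)=(2+o(1))\delta .
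$$
The square root is operator monotone, so $y:=x-\sqrt{1-q}\,Q$ is positive and $x\geq\sqrt q\,\Xi^{1/2}$. As $\Xi$ is a density matrix of rank at most $k$, we have $\tr(\Xi^{3/2})\geq k^{-1/2}$. Together with $\tr(Q\Xi)\leq9/k$, this gives
$$
\tr(y\Xi)\geq\sqrt{q/k}-9/k=(\ell-9)/k .
$$
Expanding $\tr(x\Psi_i(x))$ and dropping two nonnegative terms, we get for $i=1,2$
$$
T\tr(x\Psi_i(x))\geq2T\sqrt{1-q}\,\tr(y\Xi)\geq(2-o(1))\delta .
$$
The quantity in the statement is therefore at least $(2-o(1))\delta$.
\end{proof}

\subsection{Gluing a scalar vertex}

We join the vertex $M_n$ to a vertex $\bc$ by an edge of energy $\tau(|x-z|^2)$. The harmonic extension of $x$ to the new vertex is $z=\tau(x)$, and it leaves the energy $\Var(x)=\tau(|x-\tau(x)|^2)$. This is the form of the depolarizing generator $\id-\tau$. The next lemma shows that such an edge absorbs a large defect at almost no extra cost.

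\begin{lem}\label{tight}
For every $\eta>0$ there is $c(\eta)$ with the following property. Let $c\geq c(\eta)$, and let $\ce$ be the form of a generator such that
$$
\Ent(y^2)\leq\ce[y]+c\,\tau(y^2),\qquad y\geq0 .
$$
Then $\Ent(x^2)\leq\ce[x]+(c+\eta)\Var(x)$ for all $x\geq0$.
\end{lem}
\begin{proof}
Choose $c(\eta)\geq5$ with $c(\eta)\geq16\log v+14-\eta v/2$ for all $v\geq2$. Assume $\tau(x^2)=1$, and set $a=\tau(x)\in(0,1]$, $y=(x-2)_+$ and $g(v)=v^2\log v^2$. Since $\tau(y^2)\leq1$, we have $\Ent(y^2)\geq\tau(g(y))$. Since $\ce[y]\leq\ce[x]$, the hypothesis gives
$$
\Ent(x^2)-\ce[x]\leq\tau(R(x)),\qquad R(v)=g(v)-g((v-2)_+)+c\,(v-2)_+^2 .
$$
We claim that
\begin{equation}\label{pointwise}
R(v)\leq g(a)+g'(a)(v-a)+(c+\eta)(v-a)^2,\qquad v\geq0 .
\end{equation}
As $g(a)\leq0$, the lemma follows by evaluating \eqref{pointwise} at $x$ and applying $\tau$.

For $v\leq2$ we have $R(v)=g(v)$, and \eqref{pointwise} holds because $g''\leq9$ on $(0,2]$. Let $v\geq2$. We have $|g|\leq1$ and $|g'|\leq2$ on $[0,1]$, and $g'$ is increasing on $[1,\infty)$. So $g(v)-g(v-2)\leq2g'(v)=8v\log v+4v$, and
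$$
R(v)-g(a)-g'(a)(v-a)\leq c(v-2)^2+8v\log v+7v .
$$
On the other hand,
$$
(c+\eta)(v-a)^2\geq(c+\eta)(v-1)^2\geq c(v-2)^2+cv/2+\eta v^2/4 .
$$
The choice of $c(\eta)$ now gives \eqref{pointwise}.
\end{proof}

Putting the two subsections together, we obtain the first example.

\begin{thm}\label{LSI}
Let $k$ be large, and let $n$ be large in terms of $k$. Then the generator
$$
\cl=T(\id-\Psi)+\big(\log n-T+\tfrac{13}{16}\delta\big)(\id-\tau)
$$
on $M_n(\bc)$ satisfies $\alpha_2(\cl^{(2)})<1\leq\alpha_2(\cl)$.
\end{thm}
\begin{proof}
Put $c=\log n-T+\frac34\delta$ and $\eta=\delta/16$, and take $n$ so large that $c\geq c(\eta)$. If $x\geq0$, $\tr(x^2)=1$ and $y=\sqrt n\,x$, then $\tau(y^2)=1$ and
$$
\Ent(y^2)=\log n-S(x^2),\qquad\tau(y\ck y)=T-T\tr(x\Psi(x)).
$$
By Proposition \ref{gain2} (1) and homogeneity, $\ck$ satisfies the hypothesis of Lemma \ref{tight}. Hence $\alpha_2(\cl)\geq1$.

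Now let $y=nx$, with $x$ as in Proposition \ref{gain2} (2), so that $y$ is a unit vector of $L^2(\tau\otimes\tau)$. Each of the two depolarizing terms of $\cl^{(2)}$ contributes at most $c+\eta$ to $\ce^{(2)}[y]$. Therefore
$$
\Ent(y^2)-\ce^{(2)}[y]\geq2\log n-2T+\tfrac74\delta-2(c+\eta)=\delta/8>0 .\qedhere
$$
\end{proof}

\begin{cor}
Let $\cl$ be as in Theorem \ref{LSI}, and $q(t)=1+e^{4t}$. For the $L^p$ norms of the normalized traces, $\|e^{-t\cl}\|_{2\to q(t)}=1$ for all $t\geq0$, while $\|e^{-t\cl}\otimes e^{-t\cl}\|_{2\to q(t)}>1$ for all small $t>0$.
\end{cor}
\begin{proof}
This is the argument of Gross. For positive invertible $x$, $x_t=e^{-t\cl}x$ and $q=q(t)$,
$$
\tau(x_t^q)\,\frac d{dt}\log\|x_t\|_q=\frac{4(q-1)}{q^2}\Ent(x_t^q)-\ce(x_t^{q-1},x_t).
$$
For $u,v>0$ one has $(u^{q-1}-v^{q-1})(u-v)\geq\frac{4(q-1)}{q^2}(u^{q/2}-v^{q/2})^2$. By \eqref{graph} and $\alpha_2(\cl)\geq1$, the derivative is nonpositive. The norm of a completely positive map from $L^p$ to $L^q$ is attained on positive elements \cite{Au}, so the first claim follows. For $\cl^{(2)}$, the right-hand side at $t=0$ is $\Ent(x^2)-\ce^{(2)}[x]$. By Theorem \ref{LSI} and continuity, this is positive for some positive invertible $x$.
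\end{proof}

\section{The modified logarithmic Sobolev inequality}

In this section the loops are given a small weight:
$$
T=1/k,\qquad\ck=T(\id-\Psi),\qquad A=2\ell,\qquad G=T\big(A+\log A+\tfrac34\big).
$$
We shall use twice the elementary inequality
\begin{equation}\label{elem}
ur+v\log(1/r)\geq v\big(1+\log(u/v)\big),\qquad u,v,r>0 .
\end{equation}

\subsection{One copy and two copies of the vertex}

\begin{prop}\label{gain1}
For $k$ large the following statements hold.
\begin{enumerate}
\item Every invertible density matrix $\rho\in M_n$ satisfies
$$S(\rho)+\tr(\ck(\rho)\log\rho)\geq G .$$
\item Some invertible density matrix $\rho\in M_n\otimes M_n$ satisfies
$$S(\rho)+\tr(\ck^{(2)}(\rho)\log\rho)\leq2G-T/2 .$$
\end{enumerate}
\end{prop}
\begin{proof}
$(1)$ The left-hand side is
$$F=(1-T)S(\rho)+T\tr(\Psi(\rho)\log\rho^{-1}).$$
Write $\rho=\sum_jr_jP_j$, with orthogonal rank-one projections $P_j$ and $r_1\geq r_2\geq\dots$, and set $\nu_j=\tr(P_j\Psi(P_1))$ and $\theta=1-k^{-1/2}$. If $r_1\leq\theta$, then $S(\rho)\geq\log(1/r_1)\geq k^{-1/2}$, and $F\geq G$ for $k$ large. Otherwise $\Psi(\rho)\geq\theta\Psi(P_1)$, hence
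\begin{equation}\label{Flow}
F\geq\theta\sum_{j\geq2}(r_j+T\nu_j)\log(1/r_j).
\end{equation}

Let $B=A-2\log A$. We claim that, for $k$ large, $0<r\leq1/2$ and $0<v\leq9e^{-A}$,
\begin{equation}\label{scalar}
(r+v)\log(1/r)\geq v\big(1+\log(B/v)\big).
\end{equation}
If $r\leq e^{-B}$, this follows from \eqref{elem} with $u=B$. If $r>e^{-B}=A^2e^{-A}$, the left-hand side is at least $A^2e^{-A}\log2$. The right-hand side increases with $v$, so it is at most $9e^{-A}(1+\log B+A)$. This proves the claim.

By Proposition \ref{loops} (1), $T\nu_j\leq9/k^2=9e^{-A}$, and $s=\sum_{j\geq2}\nu_j$ lies in $[1-9/k,1]$. By Jensen's inequality and the same proposition,
$$
\sum_{j\geq2}\nu_j\log(1/\nu_j)\geq s\log\frac s{\sum_{j\geq2}\nu_j^2}\geq\ell-o(1).
$$
Inserting \eqref{scalar} with $v=T\nu_j$ in \eqref{Flow}, we obtain
$$
F\geq\theta T\big(s(1+\log B+\ell)+\ell-o(1)\big)\geq T\big(A+\log A+1-o(1)\big).
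$$

$(2)$ Put $q=2T/A$ and $\rho_0=(1-q)\sum_{j\geq0}q^j\Psi_1^j(Q)$. Thus $\rho_0=\sum_\omega p_\omega Q_\omega$, where $\omega$ runs over all finite, not necessarily reduced, words in $\Sigma$, $Q_\omega$ is the projection onto $(U_\omega\otimes1)\Omega$, and $p_\omega=(1-q)(q/k)^{|\omega|}$. For small $t>0$ let $\rho=(1-t)\rho_0+tn^{-2}1$. The maps $\Psi_1,\Psi_2$ commute and agree on $Q$, so they agree on $\rho$. The left-hand side in (2) is then
$$
F=\tr\big(((1-2T)\rho+2T\Psi_1(\rho))\log\rho^{-1}\big).
$$
From $\rho\geq(1-t)p_\omega Q_\omega$ we get $\tr(Q_\omega\rho^{-1})\leq1/((1-t)p_\omega)$. By concavity of the logarithm,
$$
\tr(Q_\omega\log\rho^{-1})\leq\log\frac1{(1-t)(1-q)}+|\omega|\log\frac kq .
$$
The mean of $|\omega|$ is $q/(1-q)$, and $\Psi_1$ adds one letter to each word. Hence
$$
F\leq\log\frac1{(1-t)(1-q)}+\Big(\frac q{1-q}+2T\Big)\log\frac kq+t\log\frac{n^2}t .
$$
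Since $\log(k/q)=A+\log A-\log2$, the limit of the right-hand side as $t\to0$ is
$$2T\big(A+\log A+1-\log2+o(1)\big).$$
As $\log2>1/2$, this is smaller than $2G-T/2$ for $k$ large.
\end{proof}

\subsection{Gluing a path}

We now fix $k$ and $n$ as in Proposition \ref{gain1}, and let an integer $d$ tend to infinity. The symbols $o$, $O$ and $\asymp$ refer to this limit. Set $\eps=1/d$, $\Lambda=\log d$, $\eta=T/8$, and define $\mu$ and $b$ by
\begin{equation}\label{mub}
3+3\log(1/\mu)=\Lambda-G+\eta,\qquad \tfrac23\Lambda\,b\mu=3 .
\end{equation}
Thus $\mu\asymp e^{-\Lambda/3}$ and $b\asymp e^{\Lambda/3}/\Lambda$.

Consider a path with vertices $0,1,2$, carrying the algebra $\cam=M_n\oplus M_n\oplus\bc$. We embed it block diagonally in $M_d$, the last summand having multiplicity $d-2n$. The normalized trace restricts to
$$\tau(x_0,x_1,z)=\eps\tr x_0+\eps\tr x_1+(1-2n\eps)z.$$

\begin{dfn}\label{path}
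The energy of $x=(x_0,x_1,z)\in\cam$ is
$$
\ce[x]=\eps\Big(\tr(x_0^*\ck x_0)+3\tr|x_0-x_1|^2+b\tr|x_1-z|^2\Big).
$$
\end{dfn}

The corresponding operator is
$$
\cl x=\Big(\ck x_0+3(x_0-x_1),\ 3(x_1-x_0)+b(x_1-z),\ \frac{b\eps\,(nz-\tr x_1)}{1-2n\eps}\Big).
$$
It is a generator, since $\id-\cl/\kappa$ is unital and completely positive for $\kappa$ large. The middle vertex serves to keep the flow of mass into the scalar vertex small, because this flow erases the correlations with a second copy.

For positive invertible matrices, or positive numbers, $u$ and $v$, set
$$
D(u,v)=\tr(u\log u-u\log v-u+v),\qquad J(u,v)=D(u,v)+D(v,u).
$$
Both are nonnegative and homogeneous of degree one. Neither increases when a trace-preserving completely positive map is applied to $u$ and $v$ \cite{Li}. For $f=(f_0,f_1,z)$ positive and invertible, and $\sigma_i=\eps f_i$,
\begin{equation}\label{production}
\ce(f,\log f)=\tr(\ck(\sigma_0)\log\sigma_0)+3J(\sigma_0,\sigma_1)+bJ(\sigma_1,\eps z1),
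\end{equation}
and the three terms are nonnegative.

\begin{lem}\label{triangle}
If $b\geq9$, $0<u\leq(b/6)^3$ and $v>0$, then
$$D(u,1)\leq3D(u,v)+\tfrac b2D(v,1).$$
\end{lem}
\begin{proof}
For every real $h$ we have $D(u,v)\geq uh-v(e^h-1)$. Let $t=u^{1/3}$. Taking $h=\log t$ gives $3D(u,v)\geq u\log u-3v(t-1)$. For the pair $(v,1)$ take $h=6(t-1)/b$. Then $|h|\leq1$, so $e^h-1\leq h+h^2$, and
$$
\tfrac b2D(v,1)\geq3v(t-1)-3(t-1)-2(t-1)^2 .
$$
Add the two bounds, and use $u-1=3(t-1)+(t+2)(t-1)^2$.
\end{proof}

\begin{prop}\label{lower}
For $d$ large, $\alpha_1(\cl)\geq1$.
\end{prop}
\begin{proof}
Let $f$ be as above with $\tau(f)=1$, and set $m_i=\tr\sigma_i$. For $d$ large we have $z\leq2$. We distinguish three cases. All the error terms are uniform in $f$.

\smallskip
$(a)$ Suppose $m_1\geq\Lambda^{-6}$. The last term of \eqref{production} is at least $bJ(m_1,n\eps z)\geq b\Lambda^{-6}/2\geq\Lambda$. On the other hand $f\leq d$, so $\Ent(f)\leq\Lambda$.

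\smallskip
$(b)$ Suppose $m_1<\Lambda^{-6}$ and $m_0\geq\Lambda^{-4}$. With $\rho=\sigma_0/m_0$,
$$
\Ent(f)\leq m_0(\Lambda-S(\rho))+m_1\Lambda+O(\eps)=m_0\big(\Lambda-S(\rho)+o(1)\big).
$$
By Proposition \ref{gain1} (1), the first term of \eqref{production} is at least $m_0(G-S(\rho))$. The sum of the other two is at least
$$W=3J(m_0,m_1)+bJ(m_1,n\eps z).$$
In view of \eqref{mub}, and since $\eta>0$ is fixed, it is enough to show that
\begin{equation}\label{W}
W\geq m_0\big(3+3\log(1/\mu)-o(1)\big).
\end{equation}
Let $t=m_1/m_0\leq\Lambda^{-2}$. Then $J(m_0,m_1)=m_0(\log(1/t)-o(1))$, which proves \eqref{W} when $t\leq\mu/e$. When $t>\mu/e$, we have $\log(m_1/(n\eps z))\geq\frac23\Lambda-O(\log\Lambda)$. By \eqref{mub},
$$
bJ(m_1,n\eps z)\geq3m_0(1-o(1))\,t/\mu ,
$$
and \eqref{W} follows from \eqref{elem} with $r=t$, $u=(1-o(1))/\mu$ and $v=1$.

\smallskip
$(c)$ Suppose $m_1<\Lambda^{-6}$ and $m_0<\Lambda^{-4}$. Then $z\geq1/2$. Since $z-1-\log z\geq0$,
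$$
\Ent(f)\leq\tau\big(f\log(f/z)-f+z\big)=D(\sigma_0,\eps z1)+D(\sigma_1,\eps z1).
$$
The second summand is at most $\frac b2J(\sigma_1,\eps z1)$. For the first, choose a basis in which $f_0$ is diagonal, and let $u_j$, $v_j$ be the diagonal entries of $f_0/z$, $f_1/z$. We have $u_j\leq2e^\Lambda\Lambda^{-4}\leq(b/6)^3$. By Lemma \ref{triangle}, and by monotonicity under the restriction of a matrix to its diagonal,
\begin{align*}
D(\sigma_0,\eps z1)&\leq\eps z\sum_j\Big(3D(u_j,v_j)+\frac b2D(v_j,1)\Big)\\
&\leq3J(\sigma_0,\sigma_1)+\frac b2J(\sigma_1,\eps z1).
\end{align*}
Hence $\Ent(f)\leq\ce(f,\log f)$ in this case too.
\end{proof}

\begin{prop}\label{upper}
For $d$ large, $\alpha_1(\cl^{(2)})<1$.
\end{prop}
\begin{proof}
Let $\rho$ be given by Proposition \ref{gain1} (2), and set $(w_0,w_1,w_2)=(1,\mu,\Lambda^{-2})$. Consider the central element
$$
\phi=\Big(\frac{w_0}{n\eps},\frac{w_1}{n\eps},\frac{w_2}{1-2n\eps}\Big)\in\cam .
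$$
The algebra $\cam\otimes\cam$ has nine summands, labelled by the pairs $(i,j)$ of vertices. Let $R$ be equal to $n^2\rho$ on the four summands with $i,j\leq1$, and to the identity on the others, and put $f=(\phi\otimes\phi)R$. The component $f_{ij}$ has mass $w_iw_j$ for $\tau\otimes\tau$.

We have $f_{00}=\eps^{-2}\rho$. The other components have total mass $O(\Lambda^{-2})$, and $\|\log f\|=O(\Lambda)$. Therefore
\begin{equation}\label{entf}
\Ent(f)=2\Lambda-S(\rho)+o(1).
\end{equation}

The contribution of $\cl\otimes\id$ to $\ce^{(2)}(f,\log f)$ is a sum over the vertex $j$ of the second factor. Set $\gamma=\eps w_2/(n(1-2n\eps))$. As in \eqref{production}, the term $j=0$ is
$$
\tr\big((\ck\otimes\id)(\rho)\log\rho\big)+3J(\rho,\mu\rho)+bJ(\mu\rho,\gamma1).
$$
Here $J(\rho,\mu\rho)\leq\log(1/\mu)$. Since $\log(\mu/\gamma)=\frac23\Lambda+O(\log\Lambda)$, \eqref{mub} gives
$$bJ(\mu\rho,\gamma1)=b\mu\big(\log(\mu/\gamma)+O(1)\big)=3+o(1).$$
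The term $j=1$ is $\mu$ times the term $j=0$, hence it is $O(\mu\Lambda)$. The term $j=2$ equals $w_2(3J(1,\mu)+bJ(\mu,n^2\gamma))=O(\Lambda^{-1})$. The contribution of $\id\otimes\cl$ is computed in the same way. Using \eqref{mub} again,
$$
\ce^{(2)}(f,\log f)\leq\tr(\ck^{(2)}(\rho)\log\rho)+2(\Lambda-G+\eta)+o(1).
$$
Subtracting \eqref{entf}, and recalling the choice of $\rho$, we get
$$
\ce^{(2)}(f,\log f)-\Ent(f)\leq-T/2+2\eta+o(1)=-T/4+o(1).\qedhere
$$
\end{proof}

\subsection{Passing to a full matrix algebra}

The results of this section give the second example.

\begin{thm}\label{MLSI}
For every large $d$ there is a generator $\widetilde\cl$ on $M_d(\bc)$ such that $\alpha_1(\widetilde\cl^{(2)})<1\leq\alpha_1(\widetilde\cl)$.
\end{thm}
\begin{proof}
Write the generator of Definition \ref{path} as $\cl=\kappa(\id-\Theta)$, with $\kappa\geq1$. Let $E:M_d\to\cam$ be the trace-preserving conditional expectation, and set $\widetilde\cl=\kappa(\id-\Theta E)$. This is a generator which extends $\cl$. So $\alpha_1(\widetilde\cl^{(2)})<1$ by Proposition \ref{upper}.

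Let $f\in M_d$ be positive and invertible. The logarithm is operator concave, hence $E(\log f)\leq\log Ef$. As $\Theta Ef$ is a positive element of $\cam$, it follows that $\tau(\Theta(Ef)\log f)\leq\tau(\Theta(Ef)\log Ef)$. Therefore
$$
\tau(\widetilde\cl(f)\log f)\geq\kappa\big(\Ent(f)-\Ent(Ef)\big)+\ce(Ef,\log Ef).
$$
The difference in brackets is nonnegative, and the last term is at least $\Ent(Ef)$ by Proposition \ref{lower}. Hence $\alpha_1(\widetilde\cl)\geq1$.
\end{proof}

\begin{cor}
The channels $\Phi_t=e^{-t\widetilde\cl}$ satisfy $\Ent(\Phi_tf)\leq e^{-t}\Ent(f)$ for all $f\geq0$ and $t\geq0$. However, there is $f\geq0$ in $M_d\otimes M_d$ such that $\Ent((\Phi_t\otimes\Phi_t)f)>e^{-t}\Ent(f)$ for all small $t>0$.
\end{cor}
\begin{proof}
For any generator, and any positive invertible $f$ with evolution $f_t$, the derivative of $\Ent(f_t)$ is $-\ce(f_t,\log f_t)$. Both claims follow from Theorem \ref{MLSI}, the first one extending to all $f\geq0$ by continuity.
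\end{proof}

\end{document}
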